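\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\allowdisplaybreaks

\title[Vanishing viscosity for gSQG]{Non-existence of the vanishing viscosity limit for the generalized surface quasi-geostrophic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that vanishing viscosity does not select a solution of the unforced generalized surface quasi-geostrophic equations (gSQG) for $0<\gamma\le1$, which includes SQG. Given any sequence of viscosities tending to zero, we construct a fixed nonnegative, compactly supported datum whose viscous solutions accumulate on uncountably many bounded weak solutions, on every time interval. The datum lies in $C^\alpha\cap H^s$ for all exponents below the threshold of local well-posedness. It is an arbitrarily small $C^K$ perturbation of a stationary vortex.
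\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the generalized surface quasi-geostrophic equations with viscosity $\nu\ge0$:
\begin{equation}\label{gSQG}
\left\{\begin{array}{ll}
\partial_t\theta+u\cdot\nabla\theta=\nu\Delta\theta,&\text{in }[0,\infty)\times\R^2,\\
u=u[\theta]:=-\nabla^\perp T\theta,&T:=(-\Delta)^{-1+\frac\gamma2},\\
\theta(0,\cdot)=\theta_0.
\end{array}\right.
\end{equation}
For $\nu=0$, the value $\gamma=0$ gives the Euler equations and $\gamma=1$ gives SQG \cite{CMT}. The intermediate models were introduced in \cite{CFMR}. Throughout, $\gamma\in(0,1]$, so that $T$ has kernel $c_\gamma|x|^{-\gamma}$ with $c_\gamma>0$.

For $\nu>0$ and H\"older continuous, compactly supported data, \eqref{gSQG} has a unique global solution $\theta^\nu$, smooth for $t>0$. As $\nu\to0$, subsequences converge to weak solutions of the inviscid problem. Garc\'ia and G\'omez-Serrano \cite{GG} constructed self-similar spirals from data with a point singularity, and suggested that such singularities should lead to non-uniqueness. The question behind any non-uniqueness scenario is whether the physical regularization restores determinism, that is, whether $\theta^\nu$ converges. We show that it need not.

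\subsection{Main result}
By a weak solution we mean a function $\theta\in L^\infty_t(L^1\cap L^\infty)$, weakly continuous in time with values in $L^2$, such that $\partial_t\theta+\nabla\cdot(\theta u[\theta])=0$ in distributions.

\begin{theo}\label{main}
Let $\gamma\in(0,1]$ and $K\in\mathbb N$, and let $\nu_j\to0$ be any sequence of positive numbers. There exist
\begin{itemize}
\item a radial, compactly supported $\bar\theta_0$, smooth away from the origin, which belongs to $C^\alpha\cap H^s$ for all $\alpha<\gamma$ and $s<1+\gamma$,
\item a compact set $\mathcal X\subset C^K_c(\R^2)$ containing $0$, and a dense $G_\delta$ subset $\mathcal G\subset\mathcal X$,
\end{itemize}
with the following property. For every $\xi\in\mathcal G$ the datum $\theta_0=\bar\theta_0+\xi$ is nonnegative, and the solutions $\theta^{\nu_j}$ of \eqref{gSQG} do not converge in $\mathcal D'((0,t_*)\times\R^2)$ for any $t_*>0$.

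More precisely, for every $t_*>0$ there are $t\in(0,t_*)$, a complex valued $\Phi\in C_c^\infty(\R^2)$ and $\eta>0$ such that, for every $\varphi\in\R$, a subsequence of $\theta^{\nu_j}$ converges weakly in $L^2$, locally uniformly in time, to a weak solution $\theta$ with datum $\theta_0$ and
$$\int\theta(t,x)\Phi(x)\,dx\in e^{i\varphi}[\eta,\infty).$$
\end{theo}

There is no force, and the datum does not depend on $j$. Since the sequence $\nu_j$ is arbitrary, no choice of viscosities defines a solution operator for gSQG. For $\xi=0$ the viscous solution is the heat flow of $\bar\theta_0$ and converges to the stationary solution. The exponents are sharp: for $\alpha>\gamma$ or $s>1+\gamma$ the velocity is Lipschitz, and in the range of local well-posedness the viscous solutions converge to the strong solution (see \cite{Wu} for $\gamma=1$).

Our data are not homogeneous, and we do not decide whether the spirals of \cite{GG} are viscous limits. We also do not treat $\gamma>1$ or fractional dissipation.

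\subsection{Non-uniqueness and selection for 2D Euler}
Bressan, Murray and Shen \cite{BM,BS} proposed a non-uniqueness scenario based on spirals. Vishik \cite{V} proved non-uniqueness with $L^p$ vorticity in the presence of a force. The unforced problem was solved recently by Choi \cite{Ch} and by Hou, Qin, Song and Zhang \cite{H1,H2}; see also Coiculescu \cite{Co}. All these unforced constructions use a cascade of instabilities running from small to large scales.

Regarding selection, Bardos, Titi and Wiedemann \cite{BTW} exhibited data for which viscosity singles out one of infinitely many weak solutions. Albritton, Colombo and Mescolini \cite{ACM} obtained different viscous limits in Vishik's forced setting, with data depending on $\nu$. See \cite{BCCDS} for forced flows in three dimensions. The Hexagon manuscript \cite{Hex}, which we know only through its description in \cite{Ch,H1,H2}, announces two viscous limits for unforced 2D Euler, built from concentric unstable profiles. It is the closest statement to Theorem \ref{main}.

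\subsection{Weak solutions and inviscid limits for SQG and gSQG}
Global weak solutions of SQG are due to Resnick \cite{R} and Marchand \cite{M}. Compactness and conservation of the Hamiltonian in the inviscid limit are studied in \cite{DLP,DY}. Convex integration gives non-uniqueness for very rough solutions \cite{BSV}, and has reached $\theta\in L^p$ with $p$ slightly above $4/3$ \cite{BJN}. Castro, Faraco, Mengual and Solera \cite{CFMS} constructed unstable vortices and proved non-uniqueness in all supercritical Sobolev spaces with a force. See \cite{MS} for the forced dissipative equations. We are not aware of a published result on the failure of the inviscid limit for these equations.

\subsection{Main ideas of the proof}
The vortex $\bar\theta_0$ is a sum of concentric rescaled copies of one unstable ring. The $n$-th ring has radius $r_n\to0$, and its growth rate is proportional to $A_n=q^n$, with $q>1$ close to $1$. The perturbation $\xi$ places a tiny seed on each ring but the outermost. For a suitable viscosity, the $N$-th ring is almost inviscid while all smaller rings are damped. Its seed grows first, and its far field excites ring $N-1$, which excites ring $N-2$, and so on. The delays are summable, so a fixed ring inherits the phase of the $N$-th seed. As $\nu\to0$, the flow reads different seeds.

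The cascade itself comes from \cite{Ch,H1,H2,Co,Hex}. The choice of nearly equal consecutive time scales, which keeps the transfer from vanishing, appears in \cite{H2}. For Euler, a ring that has left the linear regime still evolves in Yudovich's class. For $\gamma>0$ no regularity or uniqueness is available at that point, and for $\gamma=1$ even the velocity may be unbounded.

We therefore use only two facts about the saturated region: its mass and its radius. The radius is controlled, uniformly in $\nu$, by Proposition \ref{confine}. The signal that a ring passes on during its linear phase exceeds, by a factor of order $(q-1)^{-1}$, anything it can emit afterwards. Since the phase is transmitted with small errors that accumulate over infinitely many steps, we follow its winding number instead of its value.

\subsection{Organization of the paper}
Section \ref{s2} recalls the viscous theory and computes the linearized operator. Section \ref{s3} constructs the unstable ring. Section \ref{s4} introduces the norms and proves the a priori estimates. Section \ref{s5} analyzes the cascade, and Section \ref{s6} proves Theorem \ref{main}. Appendix \ref{ap} collects some properties of the kernels.

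\section{The viscous problem and the linearized operator}\label{s2}

This section fixes the setting. We identify $\R^2$ with $\mathbb C$ and use polar coordinates $(r,\vartheta)$. We write $B_R$ for the ball of radius $R$ centered at $0$, and $f^{\neq}$ for $f$ minus its angular mean. A function is \emph{symmetric} if it is invariant under rotation by $2\pi/m$. Note that
$$x\cdot u[f]=\partial_\vartheta Tf.$$

\subsection{The viscous problem}
Let $0<\nu\le1$, and let $\theta_0$ be H\"older continuous with compact support. The velocity is bounded in $L^4$ by $C\|\theta\|_{L^1\cap L^\infty}$, which is a subcritical bound. The maximum principle, together with Duhamel's formula on intervals of length $c\nu^3$, gives the following standard facts.

There is a unique global solution, and its $L^p$ norms do not increase. It is smooth for $t>0$, and up to $t=0$ wherever $\theta_0$ is smooth. It preserves symmetry, depends continuously on $\theta_0$, and satisfies $u\in L^1_{\rm loc}([0,\infty);L^\infty)$. The same theory applies to
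\begin{equation}\label{lin}
\partial_tf+u\cdot\nabla f=\nu\Delta f.
\end{equation}
If $\theta_0$ and $f(0)$ have norm at most $1$ in $L^1\cap L^\infty$, then
\begin{equation}\label{smooth}
\|f(t)\|_{H^l}\le C_l(\nu t)^{-C_l},\qquad 0<t\le1,\quad l\in\mathbb N.
\end{equation}

\subsection{Linearization at a vortex}
Let $\Theta\in C_c^\infty$ be radial, with $\nabla\Theta$ supported in an annulus. Write $u[\Theta]=\Omega(r)x^\perp$ and $b=\Theta'/r$. The inviscid linearized operator is
$$Lg=-u[\Theta]\cdot\nabla g-u[g]\cdot\nabla\Theta=-\Omega\,\partial_\vartheta g-b\,\partial_\vartheta Tg.$$
Put $s=\log r$ and $\mathsf b(s)=r^{1-\gamma}\Theta'(r)$. For $n\ge1$ define
$$G_n(s)=c_\gamma\int_{-\pi}^\pi\frac{\cos n\eta\,d\eta}{(2\cosh s-2\cos\eta)^{\gamma/2}}.$$
If $g=r^{\gamma/2-2}f(s)e^{in\vartheta}$, then $Tg=r^{-\gamma/2}(G_n*f)e^{in\vartheta}$. Hence $L$ acts on $f$ as
\begin{equation}\label{Ln}
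f\longmapsto-in\,(\Omega f+\mathsf b\,G_n*f).
\end{equation}
Applying the formula for $T$ to $\partial_1\Theta=\Theta'\cos\vartheta$ gives
\begin{equation}\label{Om}
\Omega=-\big(e^{-(1+\gamma/2)s}G_1\big)*\mathsf b.
\end{equation}
By Lemma \ref{ker}(ii), the value of $\Omega$ at the origin is a multiple of $\int\mathsf b\,ds$.

\section{Spectral study}\label{s3}

We now construct the ring. Besides instability, we need a dominant simple eigenvalue, an eigenfunction that both emits and receives a far field, and no rotation at the center. Define $\mathcal M(f)=\int\bar y^{\,m}f(y)\,dy$.

\begin{pro}\label{ring}
For every sufficiently large $m$ there are annuli $\A_0\Subset\A\subset\{\frac12<r<2\}$, centered at $0$, and a radial $\Theta\in C_c^\infty$ with $\Theta\ge0$, $\Theta(0)>0$ and $\operatorname{supp}\nabla\Theta\subset\A_0$, such that:
\begin{enumerate}
\item[(i)] $\Omega$ vanishes at the origin.
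\item[(ii)] $L$ has an eigenvalue $\lambda$ with $\sigma:=\Re\lambda>0$. Its eigenfunction $\phi$ is smooth, has angular dependence $e^{im\vartheta}$, and is supported in $\A_0$. There is $\phi^*\in C^\infty(\overline\A)$, with angular dependence $e^{-im\vartheta}$, such that $a(g):=\int g\phi^*$ satisfies $a(\phi)=1$ and $a(Lg)=\lambda a(g)$.
\item[(iii)] Let $Qg=g-2\Re(a(g)\phi)$. On real symmetric functions in $L^2(\A)$ one has $\|e^{tL}Q\|\le Ce^{\sigma t/4}$ for $t\ge0$.
\item[(iv)] $\mathcal M(\phi)\ne0$ and $a(b\,r^{-m-\gamma}e^{im\vartheta})\ne0$.
\end{enumerate}
\end{pro}

The ring will be thin, so we first study its flat limit. As in the work of Lin \cite{Lin} and Vishik \cite{V}, the instability is found next to a neutral mode.

\subsection{The flat problem}
Fix a nonzero odd $\beta\in C_c^\infty(\R)$, supported in $\{\frac12\le|y|\le1\}$, with $\beta\le0$ for $y>0$. With the constants $d_\gamma,C_\gamma>0$ of Lemma \ref{ker}, set
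$$G^0_\kappa(y)=d_\gamma\int_{|y|}^\infty\frac{e^{-\kappa\tau}\,d\tau}{(\tau^2-y^2)^{\gamma/2}},\qquad E(y)=-C_\gamma\int_1^{|y|}\frac{dz}{z^\gamma},\qquad U=-E*\beta.$$
Since $E$ is even and strictly decreasing in $|y|$, the function $U$ is odd and positive for $y>0$. Thus $V=-\beta/U$ is bounded and nonnegative. Consider $\mathcal T_\kappa f=Uf+\beta\,G^0_\kappa*f$ on $L^2(-2,2)$.

\begin{pro}\label{flat}
There is $\kappa>0$ such that the non-real spectrum of $\mathcal T_\kappa$ consists of two algebraically simple eigenvalues $\pm i\omega$, with $\omega>0$. The eigenfunction $f$ for $i\omega$ satisfies $\int fe^{\pm\kappa y}dy\neq0$. For every integer $j\ge2$, the spectrum of $\mathcal T_{j\kappa}$ is real.
\end{pro}

\begin{proof}
Let $J=\{V>0\}$. On $L^2(J)$ set $\mathcal B_\kappa w=V^{1/2}G^0_\kappa*(V^{1/2}w)$ and $H=1-\mathcal B_\kappa$. The operator $\mathcal T_\kappa$ is a compact perturbation of $U$. Its generalized eigenfunctions with non-real eigenvalue lie in $V^{1/2}L^2(J)$, and
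$$\mathcal T_\kappa(V^{1/2}w)=V^{1/2}UHw.$$
It therefore suffices to study $UH$. Note that $U$ is invertible on $L^2(J)$.

The operator $\mathcal B_\kappa$ is compact and self-adjoint, with positive kernel. Its norm is a simple eigenvalue with a positive even eigenfunction. This norm is continuous and strictly decreasing in $\kappa$, and tends to $0$ as $\kappa\to\infty$. It tends to $\infty$ as $\kappa\to0$, because $\gamma\le1$. Let $\kappa_*$ be the value at which it equals $1$, and take $\kappa<\kappa_*$ close to $\kappa_*$.

For $j\ge2$ the operator $1-\mathcal B_{j\kappa}$ is positive definite. Hence $U(1-\mathcal B_{j\kappa})$ is similar to a self-adjoint operator.

For $j=1$, let $H_e$ and $H_o$ be the restrictions of $H$ to even and odd functions. Then $H_o$ is positive definite, while $H_e$ is invertible with exactly one negative direction. In the coordinates $(w_e,UH_ow_o)$, the operator $UH$ becomes
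$$\begin{pmatrix}0&1\\ MH_e&0\end{pmatrix},\qquad M=UH_oU>0.$$
The operator $MH_e$ is similar to $M^{1/2}H_eM^{1/2}$. The latter has one simple negative eigenvalue $-\omega^2$, and the rest of its spectrum is positive. This proves the spectral claim.

Finally, $\omega\to0$ as $\kappa\uparrow\kappa_*$. A normalized eigenfunction satisfies $Hw=i\omega U^{-1}w\to0$. Up to a phase, it therefore converges in $L^2$ to the positive eigenfunction of $\mathcal B_{\kappa_*}$. Hence $\int V^{1/2}we^{\pm\kappa y}\ne0$ for $\kappa$ close to $\kappa_*$.
\end{proof}

\subsection{Thin rings}

\begin{proof}[Proof of Proposition \ref{ring}]
Take $\kappa$ from Proposition \ref{flat} and set
$$h=\kappa/m,\qquad \mathsf b(s)=h^{\gamma-1}\beta(s/h),\qquad \A=\{|s|<2h\},\qquad \A_0=\{|s|<3h/2\}.$$
This determines a compactly supported $\Theta$. It first increases and then decreases, and $\Theta(0)=-\int e^{\gamma s}\mathsf b\,ds>0$. Since $\mathsf b$ is odd, (i) holds.

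In the variable $y=s/h$, the operator \eqref{Ln} with $n=jm$ reads
$$L^h_jf=-ij\kappa\,(U^hf+\beta\,G^h_{j\kappa}*f),\qquad U^h=\Omega/h,\qquad G^h_{j\kappa}(y)=h^{\gamma-1}G_{jm}(hy).$$
By Lemma \ref{ker}(i), $0<G^h_{j\kappa}\le G^0_{j\kappa}$, and $G^h_{j\kappa}\to G^0_{j\kappa}$ in $L^1$ as $h\to0$. By \eqref{Om}, Lemma \ref{ker}(iii) and $\int\beta=0$, we have $U^h\to U$ uniformly on $(-2,2)$. Thus $L^h_j\to-ij\kappa\mathcal T_{j\kappa}$ in operator norm for each $j$. For large $j$ we use instead
$$\Re\langle L^h_jf,f\rangle\le Cj\kappa\,\|f\|_2^2\int|y|G^0_{j\kappa}\,dy=C(j\kappa)^{\gamma-2}\|f\|_2^2,$$
which holds uniformly in $h$. Choose $j_0$ so that the last coefficient is below $\kappa\omega/8$ for $j>j_0$.

For small $h$, the operator $L^h_1$ has a simple eigenvalue $\lambda$ close to $\kappa\omega$, with eigenfunction $f^h\to f$ in $L^2$. The remaining spectrum of the bounded operators $L^h_1,\dots,L^h_{j_0}$ lies in $\{\Re<\sigma/5\}$. The mode $j=0$ is annihilated by $L$, and the negative modes are obtained by conjugation. This gives (iii).

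The identity $(\lambda+im\Omega)\phi=-im\,b\,T\phi$ shows that $\phi$ is supported in $\operatorname{supp}b$, and by iteration that it is smooth. By the symmetry of $T$, the radial part of $\phi^*$ is a nonzero multiple of that of $T\phi/(\lambda+im\Omega)$. In particular $b\phi^*$ and $\phi$ have proportional radial parts. The two numbers in (iv) are therefore nonzero multiples of
$$\int f^h(y)e^{\pm(\kappa+h\gamma/2)y}\,dy,$$
and these do not vanish for small $h$.
\end{proof}

\section{Function spaces and a priori estimates}\label{s4}

From now on $m\ge\max\{K+3,5\}$ and the ring are fixed. Unless stated otherwise, the constants in $C$, $O$ and $\lesssim$ depend only on $\gamma$ and on the ring. Derivatives of norms are understood as upper Dini derivatives.

\subsection{An adapted norm}
The use of polar derivatives goes back to \cite{V}. The splitting of $L$ into a skew-adjoint part and a compact commutator is as in \cite{CFMS}.

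\begin{pro}\label{energy}
On real symmetric $H^3$ functions supported in $\overline\A$ there is an equivalent norm
$$\|g\|^2=|a(g)|^2+[Qg]^2$$
with the following property. Let $g$ be smooth, symmetric and compactly supported in $\A$, and assume that
$$\partial_tg=ALg+\mu\Delta g-v\cdot\nabla g-F,\qquad A,\mu\ge0,\qquad\nabla\cdot v=0,$$
with $v$ equivariant. Put $R=(\mu+\|v\|_{H^3(\A)})\|g\|$. Then
\begin{gather*}
|a(g)'-A\lambda a(g)+a(F)|\le CR,\qquad [Qg]'\le\tfrac\sigma3A[Qg]+C(R+\|F\|),\\
\|g\|'\le\sigma A\|g\|+C(R+\|F\|).
\end{gather*}
\end{pro}

\begin{proof}
Let $S=x\cdot\nabla$, and let $D$ range over the operators $(\iota S)^i\partial_\vartheta^j$ with $i+j\le3$. Set $|f|_3^2=\sum_D\|Df\|_2^2$. For functions supported in $\overline\A$, this is equivalent to the $H^3$ norm.

The field $\partial_\vartheta$ commutes with $L$. Moreover $S\partial_\vartheta T=\partial_\vartheta T(S+2-\gamma)$, and $\partial_\vartheta T$ is bounded on $L^2(\A)$. Hence $\|[D,L]f\|_2\le C\iota|f|_3$, with $C$ independent of $\iota\le1$. The symmetric part of $L$ is $-\frac12[b,\partial_\vartheta T]$. Its kernel is $O(|x-y|^{-\gamma})$, so it is compact on $L^2(\A)$. Fixing $\iota$ small and using Ehrling's lemma, we get
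$$\langle Lf,f\rangle_3\le\tfrac\sigma3|f|_3^2+C_1\|f\|_2^2.$$
On the range of $Q$ define $|f|_*^2=\int_0^\infty e^{-2\sigma t/3}\|e^{tL}f\|_2^2\,dt$. Then $|f|_*\lesssim\|f\|_2$ and
$$\langle Lf,f\rangle_*=\tfrac\sigma3|f|_*^2-\tfrac12\|f\|_2^2.$$
Put $[f]^2=|f|_3^2+2C_1|f|_*^2$. For the associated scalar product, $\langle Lf,f\rangle\le\frac\sigma3[f]^2$.

It remains to treat $\mathcal N=\mu\Delta-v\cdot\nabla$. We have $\|\mathcal Ng\|_2\lesssim R$. This controls $a(\mathcal Ng)$ and the contribution of $\mathcal N$ to $|\cdot|_*$. Since $\phi$ is smooth, $Q\mathcal Ng=\mathcal NQg+O(R)$ in $H^3$. Finally, G\aa rding's inequality and the usual commutator estimate for a divergence-free field give
$$\langle\mathcal Nf,f\rangle_3\lesssim(\mu+\|v\|_{H^3(\A)})|f|_3^2.$$
This proves the first two inequalities, and the third follows from them.
\end{proof}

\subsection{Interaction between scales}

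\begin{pro}\label{inter}
{\rm(i)} Let $f$ be symmetric and supported in $B_{1/4}$. There is a constant $\kappa_m>0$ such that, in $C^3(\A)$,
\begin{gather*}
u[f]=O(\|f\|_1),\qquad x\cdot u[f]=O\Big(\int|y|^m|f^{\neq}|\Big),\\
x\cdot u[f]=\Re\big(i\kappa_m\mathcal M(f)r^{-m-\gamma}e^{im\vartheta}\big)+O\Big(\int|y|^{m+2}|f|\Big).
\end{gather*}
{\rm(ii)} Let $g$ be symmetric and supported in $\A$. Then $\|u[g]\|_{H^3(\A)}\lesssim\|g\|$ and, on $\R^2$,
$$|u[g](x)|\lesssim\min\{1,|x|\}\|g\|,\qquad|u[g^{\neq}](x)|\lesssim|x|^{m-1}\|g\|.$$
For $\eps\le\frac18$, the field $w(x)=\eps^{-1}u[g](\eps x)$ satisfies $\|w\|_{C^3(\A)}\lesssim\|g\|$ and $\|x\cdot w\|_{C^3(\A)}\lesssim\eps^{m-2}\|g\|$.
\end{pro}

\begin{proof}
For $|y|<|x|$, expand
$$|x-y|^{-\gamma}=|x|^{-\gamma}\sum_{i,j\ge0}p_ip_j(y/x)^i(\bar y/\bar x)^j,\qquad p_i=(\gamma/2)_i/i!>0.$$
In $\partial_\vartheta Tf$ only the terms with $0\ne i-j\in m\mathbb Z$ survive. The first ones are $(i,j)=(m,0)$ and $(0,m)$, and all others have $i+j\ge m+2$. This gives (i).

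For (ii), the map $g\mapsto u[g]$ has order $\gamma-1\le0$, and $u[g](0)=0$ by symmetry. The function $Tg^{\neq}$ is smooth in $B_{1/2}$ and contains only angular modes of order at least $m$. It therefore vanishes to order $m$ at the origin.
\end{proof}

\subsection{Confinement}
The first estimate requires control of the velocity only on an annulus.

\begin{pro}\label{barrier}
Let $\mathcal A\subset\A$ be a centered annulus of width $4d$. Let $f$ solve \eqref{lin}, with $|f(0)|\le M$. Assume that $f(0)$ vanishes on $\mathcal A$ and on one component $\mathcal D$ of its complement. If $\nu t\le1$ and $\int_0^t\sup_{\mathcal A}|u\cdot x/r|\le d$, then
$$|f(t)|\le C_dMe^{-d/\sqrt{\nu t}}\quad\text{on }\mathcal D.$$
\end{pro}

\begin{proof}
Let $\ell=\sqrt{\nu t}$ and $V=\sup_{\mathcal A}|u\cdot x/r|$. Choose a smooth radial $\Psi$ with $|\nabla\Psi|\le1$, equal to $-2d$ on $\mathcal D$ and to $0$ on the other component. For $C_d$ large,
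$$M\exp\Big(\ell^{-1}\Psi(x)+\ell^{-1}\int_0^{t'}V+C_d\nu t'\ell^{-2}\Big)$$
is a supersolution for $t'\in[0,t]$ and dominates $|f(0)|$. The maximum principle concludes the proof.
\end{proof}

For $\gamma=1$ a bounded scalar may generate an unbounded velocity. The next result shows that it nevertheless spreads with bounded speed.

\begin{pro}\label{confine}
Let $\varrho$ solve \eqref{lin} with $\varrho(0)=\mathbf 1_{B_\rho}$. Assume that on $(0,t]$ we have $u=v+u[f]$, where $f=0$ if $\gamma<1$, and
$$|f|\le M(t')\varrho,\qquad v\cdot x\le V(t')|x|+\Lambda(t')|x|^2,\qquad\int_0^t\Lambda\le\log2,$$
with $M,V,\Lambda\ge0$. Put $\ell=\sqrt{\nu t}$ and $R=C\big(\rho+\ell+\int_0^t(M+V)\big)$. Then, for all $d\ge0$,
$$\int_{|x|>R+d}\varrho(t)\le\pi\ell^2e^{-d/\ell}.$$
\end{pro}

\begin{proof}
Let $P(0)=2(\rho+\ell)$ and $P'=C_2(M+V+\nu/\ell)$. Define
$$y=P(t')-e^{-\int_0^{t'}\Lambda}\sqrt{|x|^2+\ell^2},\qquad w(y)=\begin{cases}(y+\ell)^{-2},&y\ge0,\\ \ell^{-2}e^{-2y/\ell},&y\le0.\end{cases}$$
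With $\eta=\max\{y,0\}+\ell$ we have $w\ge\eta^{-2}$, $w'=-2w/\eta$ and $w''\le3|w'|/\ell$. Also $|\nabla y|\le1$, $|\Delta y|\le2/\ell$ and $(\partial_t+v\cdot\nabla)y\ge P'-V$. Hence $W=\int\varrho\,w(y)\,dx$ satisfies $W(0)\le\pi$ and
\begin{equation}\label{W}
W'\le\int\varrho\,|w'|\,\big(-P'+V+5\nu/\ell+|u[f]|\big).
\end{equation}

Let $\gamma=1$. Since $\eta$ is $1$-Lipschitz in $x$, we can cover $\R^2$ by balls $D_i=B(x_i,\eta(x_i)/4)$ whose doubles $2D_i$ have bounded overlap. On each $2D_i$ the function $|w'|$ is comparable to a constant. If $x\in D_i$ and $z\notin2D_i$, then $\eta(z)\le6|x-z|$. Therefore
$$|u[f\mathbf 1_{(2D_i)^c}]|\lesssim M\int\varrho\,\eta^{-2}\le MW\quad\text{on }D_i.$$
The $L^2$ bound for the Riesz transforms and $0\le\varrho\le1$ give
$$\int_{D_i}\varrho\,|u[f\mathbf 1_{2D_i}]|\lesssim M\int_{2D_i}\varrho.$$
Summing over $i$, we obtain $\int\varrho|w'||u[f]|\lesssim M(1+W)\int\varrho|w'|$.

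For any $\gamma\in(0,1]$ and $C_2$ large, \eqref{W} now gives $W'\le0$ as long as $W\le2\pi$. Thus $W(t)\le\pi$. At time $t$ we have $w\ge\ell^{-2}e^{d/\ell}$ for $|x|\ge2P(t)+d$, and the result follows.
\end{proof}

\section{The cascade}\label{s5}

In this section we define the data and follow the viscous solution from the $N$-th ring outwards.

\subsection{The initial data}
We choose, in this order, $\delta$ small, $\zeta\le\delta^2$ small, $n_0$ large, and $N$ large. Implicit constants do not depend on these choices. We write $o(1)$ for quantities that tend to $0$ as $n_0\to\infty$, uniformly in the later choices. Set
$$q=(1-\zeta)^{-1},\qquad\Gamma=\zeta^{-2},\qquad p=m+2+\gamma.$$
For $n\ge2$ take any $\eps_n\in[n^{-8},2n^{-8}]$, and define
$$r_2=1,\qquad r_{n+1}=\eps_nr_n,\qquad A_n=q^n,\qquad c_n=\eps_n^p,\qquad s_n=r_n^{m-3}.$$
Note that $\log(1/r_n)\sim8n\log n$. Given $z=(z_n)_{n>n_0}$ with $|z_n|\le1$, and $z_{n_0}=0$, let
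\begin{equation}\label{data}
\theta_0=\sum_{n\ge n_0}A_nr_n^\gamma\big(\Theta+2s_n\Re(z_n\phi)\big)(x/r_n).
\end{equation}
We consider the viscosity
\begin{equation}\label{nu}
\nu=\nu^{(N)}:=N^{-8}A_Nr_N^2.
\end{equation}

Let $\theta$ solve \eqref{gSQG}. Let $\theta_n$ solve \eqref{lin} with the $n$-th term of \eqref{data} as datum, and put $\theta_{>n}=\theta-\sum_{k\le n}\theta_k$. Define
$$\Theta_n=e^{\nu tr_n^{-2}\Delta}\Theta,\qquad\bar\theta_n=A_nr_n^\gamma\Theta_n(x/r_n).$$
Fix annuli $\A_0\Subset\A'\Subset\A_1\Subset\A$ and a radial $\chi\in C_c^\infty(\A)$ equal to $1$ on $\A_1$. The perturbation of the $n$-th ring and its amplitude are
$$g_n(t,x)=\chi(x)\frac{(\theta_n-\bar\theta_n)(t,r_nx)}{A_nr_n^\gamma},\qquad a_n=a(g_n).$$
Thus $a_n(0)=s_nz_n$ and $Qg_n(0)=0$. By Proposition \ref{ring}(iv),
$$\varkappa:=-\frac{i\kappa_m}{2\lambda}\,\mathcal M(\phi)\,a(b\,r^{-m-\gamma}e^{im\vartheta})\neq0.$$

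\begin{pro}\label{cascade}
Let $N$ be large and $|z_N|=1$. There are times $0=t_{N+1}<t_N<\dots<t_{n_0+1}\le1$ such that, for $n_0<n\le N$:
\begin{enumerate}
\item[(i)] $t_n$ is the first time at which $|a_n|=\delta$.
\item[(ii)] On $[t_{n+1},t_n]$ we have $a_n\ne0$ and $|a_n'/a_n-A_n\lambda|\lesssim\delta A_n$. Moreover,
$$\int_{t_{n+1}}^{t_n}|a_n'/a_n-A_n\lambda|\,dt\lesssim\delta.$$
\item[(iii)] $a_{n-1}(t_n)=\zeta^{-1}c_{n-1}\,a_n(t_n)\,(\varkappa+O(\delta))$.
\item[(iv)] The bounds {\rm(B1)--(B3)} below hold on $[t_{n+1},t_n]$.
\end{enumerate}
\end{pro}

\subsection{The bootstrap assumptions}
We call $[t_{n+1},t_n]$ the $n$-th stage. In it we write
$$\tau=A_n(t-t_{n+1}),\qquad\bar a_n=|a_n(t_{n+1})|.$$
Set $\varpi=e^{-N^2}$. A quantity is \emph{negligible} if it is $O(r_N^{-C}\varpi)$. For large $N$, negligible quantities are smaller than $s_N^2$.

To control the outer rings, define
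\begin{gather*}
f_j=2s_je^{(1+\zeta/4)\sigma A_jt},\qquad E_n=\Gamma\bar a_n\big(e^{\sigma\tau}+\Gamma e^{(1-\zeta/4)\sigma\tau}\big),\\
W_{k,j}=\Gamma^{j-k}(r_j/r_k)^p,\qquad Y_k=W_{k,n}E_n+\sum_{j=k}^{n-1}W_{k,j}f_j\quad(n_0\le k<n).
\end{gather*}
We argue by descending induction on $n$. At time $t_{n+1}$ we assume
\begin{equation}\label{entry}
\begin{gathered}
[Qg_n]\le\bar a_n,\qquad\|g_k\|<Y_k\quad(k<n),\\
\bar a_N=s_N\ \text{ if }n=N,\qquad\zeta^{-1/2}c_n\le\bar a_n\le\zeta^{-2}c_n\ \text{ if }n<N.
\end{gathered}
\end{equation}
This holds for $n=N$. The bootstrap assumptions are:
\begin{enumerate}
\item[(B1)] $|a_n|\le\delta$, $[Qg_n]\le2|a_n|$ and $\frac12\bar a_ne^{\sigma\tau}\le|a_n|\le2\bar a_ne^{\sigma\tau}$.
\item[(B2)] $\|g_k\|\le Y_k$ for $k<n$.
\item[(B3)] $\|\theta_k-\bar\theta_k\|_{H^5(\R^2\setminus r_k\A_1)}\le\varpi$ for $k\le n$, and $\|\theta_{>n}\|_{H^5(|x|>r_n/8)}\le\varpi$.
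\end{enumerate}
In the next three lemmas we assume that these bounds held in the completed stages and that they hold on $[t_{n+1},t]$. All quantities involved are at least $s_N/2$, so negligible errors can always be absorbed.

\begin{lem}\label{sizes}
The following estimates hold.
\begin{enumerate}
\item[(i)] $A_nt\lesssim n\log n$, and $\nu t\le N^{-6}r_k^2$ for $k\le\min\{n+1,N\}$.
\item[(ii)] $f_k\le c_k^3$ and $Y_k\le k^{-4}$ for $k<n$.
\item[(iii)] $\sum_{k\le n}\int_0^tA_k\|g_k\|\lesssim\delta$, and $\int_0^{t_k}A_k\|g_k\|\lesssim\delta$ for $n<k\le N$.
\item[(iv)] $\sum_{j<k}(r_k/r_j)^{m-2}\|g_j\|$ is $O(k^{-2}Y_k)$ if $k<n$, and $O(n^{-2}|a_n|)$ if $k=n$.
\end{enumerate}
\end{lem}

\begin{proof}
By (B1), $\sigma\tau\le\log(1/\bar a_j)$ in the $j$-th stage. The sequence $q^{-j}\log(1/s_j)$ decreases for $j\ge n_0$. Hence, for $k\le n$,
\begin{equation}\label{time}
\sigma A_kt\le q^{k-N}\log\frac1{s_N}+\sum_{j=n}^{N-1}q^{k-j}\log\frac1{c_j}\le(1+o(1))\log\frac1{s_k}.
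\end{equation}
Together with \eqref{nu} and the decrease of $A_kr_k^2$, this gives (i).

For $k<n$, apply \eqref{time} with the index $k+1$. Since $A_k=(1-\zeta)A_{k+1}$, we get
$$(1+\zeta/4)\sigma A_kt\le(1-\zeta/2)\log(1/s_k).$$
Thus $f_k\le2s_k^{\zeta/2}\le c_k^3$. Since $E_n\le\Gamma^2$, we also have $Y_k\lesssim\Gamma^3c_k$, and (ii) follows.

Before the $k$-th stage, ring $k$ contributes $O(k^{-3}\log k)$ to the integrals in (iii). During that stage it contributes $O(\delta)$, by (B1).

For $j<k<n$ we have $Y_j=W_{j,k}Y_k+\sum_{j\le i<k}W_{j,i}f_i$ and $f_i\le(r_i/r_k)^{m-3}f_k$. Hence $Y_j\le3(r_j/r_k)^{m-3}Y_k$, which gives (iv) for $k<n$. For $k=n$ it suffices to add that
$$Y_{n-1}\lesssim\eps_{n-1}^{3-m}|a_n|.$$
Indeed, $\Gamma c_{n-1}E_n\le|a_n|$. If $n<N$, then $f_{n-1}\le c_{n-1}^3\lesssim|a_n|$. If $n=N$, then $f_{N-1}\le2s_{N-1}e^{\sigma\tau}$.
\end{proof}

\subsection{The inner region}
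Let $\chi_0$ be a radial cutoff, equal to $1$ on $B_{1/8}$ and supported in $B_{1/4}$. The effect of the inner region on the rings is measured by
$$B=\frac1{A_nr_n^p}\int|x|^m\chi_0(x/r_n)\,|\theta_{>n}^{\neq}|\,dx.$$

\begin{lem}\label{inner}
We have
$$\|\theta_{>n}\|_{L^1(|x|>r_n/16)}\lesssim e^{-r_n/(32\sqrt{\nu t})},\qquad B\lesssim\big(\zeta^{1/2}(1+\tau)^me^{-\sigma\tau}+n^{-2}\big)|a_n|.$$
In particular $B\lesssim\delta|a_n|$.
\end{lem}

\begin{proof}
We apply Proposition \ref{confine} on $(0,t]$ with $\rho=2r_{n+1}$. During a stage $n'\ge n$, write $u=u[\theta_{>n'}]+u[\sum_{k\le n'}\theta_k]$. By (B3), the radial component of the second term is that of $\sum_{k\le n'}A_kr_ku[g_k](x/r_k)$, up to a negligible error. By Proposition \ref{inter}(ii) we may take, up to such an error,
$$\Lambda=C\sum_{k\le n}A_k\|g_k\|,\qquad V=C\sum_{n<k\le n'}A_kr_k\|g_k\|.$$
The maximum principle gives $|\theta_{>n'}|\lesssim A_{n'}r_{n'+1}^\gamma\varrho$. If $\gamma=1$, take $f=\theta_{>n'}$ and $M=CA_{n'}r_{n'+1}$. If $\gamma<1$, the $L^1$ and $L^\infty$ bounds give $\|u[\theta_{>n'}]\|_\infty\lesssim A_{n'}r_{n'+1}$, and we add this term to $V$.

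Lemma \ref{sizes} yields $\int\Lambda\lesssim\delta$ and $\int(M+V)\lesssim r_{n+1}(1+\tau)$. Therefore
$$R\lesssim r_{n+1}(1+\tau)+\sqrt{\nu t}=o(r_n),$$
and the first claim follows.

\medskip\noindent$\bullet$ \emph{The case $n<N$.} Here $\sqrt{\nu t}\le N^{-3}r_{n+1}$, so the mass of $\theta_{>n}$ outside $B_{R+r_{n+1}}$ is negligible. Since $\|\theta_{>n}\|_1\lesssim A_nr_{n+1}^{2+\gamma}$, we obtain $B\lesssim c_n(1+\tau)^m$. We conclude with \eqref{entry} and (B1).

\medskip\noindent$\bullet$ \emph{The case $n=N$.} Here we use the viscosity. Rescale so that $r_N=A_N=1$, which makes the viscosity equal to $N^{-8}$. Let $\bar\theta=\sum_{j>N}\bar\theta_j$ and $D=\theta_{>N}-\bar\theta$. Since $\bar\theta$ is radial,
$$\partial_\tau D+u\cdot\nabla D-N^{-8}\Delta D=-\nabla\cdot(\bar\theta\,u[\theta^{\neq}]).$$
Consequently $(\|D\|_2^2)'\lesssim N^8\|\bar\theta\,u[\theta^{\neq}]\|_2^2$. By Proposition \ref{inter}(ii) and Lemma \ref{sizes}(iv),
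$$|u[\theta^{\neq}]|\lesssim|u[D^{\neq}]|+(1+|x|^{m-1})|a_N|.$$
Moreover $\|u[D^{\neq}]\|_{2/\gamma}\lesssim\|D\|_2$, and
$$\|\bar\theta\|_{2/(1-\gamma)}+\|(1+|x|^{m-1})\bar\theta\|_2\lesssim\eps_N.$$
It follows that $(\|D\|_2^2)'\lesssim N^{-8}(\|D\|_2^2+|a_N|^2)$. Also $\|D(0)\|_2\lesssim\eps_Ns_N$. By Gr\"onwall's inequality and (B1), $B\lesssim\|D\|_2\lesssim N^{-4}|a_N|$.
\end{proof}

\subsection{The equation for each ring}

\begin{lem}\label{eqring}
For $k\le n$,
$$\partial_tg_k=A_kLg_k+\nu r_k^{-2}\Delta g_k-v_k\cdot\nabla g_k-F_k,$$
where $v_k(x)=r_k^{-1}u(r_kx)-A_ku[\Theta](x)$, and
\begin{gather*}
\nu r_k^{-2}+\|v_k\|_{H^3(\A)}\lesssim A_k(\|g_k\|+k^{-2}),\\
\|F_k\|\lesssim\mathcal F_k,\qquad\|x\cdot v_k\|_{L^\infty(\A)}\lesssim A_k\|g_k\|+\mathcal F_k.
\end{gather*}
Here $\mathcal F_n=A_n(B+n^{-2}|a_n|)$ and, for $k<n$,
$$\mathcal F_k=\sum_{k<j<n}A_j(r_j/r_k)^pY_j+A_n(r_n/r_k)^p|a_n|+A_kk^{-2}Y_k.$$
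Moreover,
\begin{equation}\label{transfer}
-A_n^{-1}a(F_{n-1})=c_{n-1}\big(\lambda\varkappa\,a_n+O([Qg_n]+\delta|a_n|)\big)+O(n^{-2}Y_{n-1}).
\end{equation}
\end{lem}

\begin{proof}
Put $w_k=v_k-A_ku[g_k]$. Multiply the rescaled equation for $\theta_k-\bar\theta_k$ by $\chi$. This gives the stated equation with
$$F_k=\chi\,w_k\cdot\nabla\Theta_k+A_ku[g_k]\cdot(\chi\nabla\Theta_k-\nabla\Theta),$$
plus terms containing derivatives of $\chi$, which are negligible by (B3). By Lemma \ref{sizes}(i), $\Theta_k-\Theta=O(N^{-6})$ in every Sobolev norm. Since $\nabla\Theta_k$ is radial, only the component $x\cdot w_k$ enters $F_k$.

Up to negligible terms, $w_k$ is the sum of the following fields on $\A$.
\begin{itemize}
\item The field $A_ku[\Theta_k-\Theta]$. It is tangential and of size $O(A_kN^{-6})$.
\item The fields of $\bar\theta_j$ with $j<k$. They are tangential. By Proposition \ref{ring}(i), their size is $O(A_j(r_k/r_j)^2)$.
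\item The fields of $g_j$ with $j<k$. By Proposition \ref{inter}(ii), their size is $O(A_j\|g_j\|)$ and their radial component is $O(A_j(r_k/r_j)^{m-2}\|g_j\|)$.
\item The fields of $\theta_j$ with $k<j\le n$, and that of $\theta_{>n}$. By Proposition \ref{inter}(i), their total size is $O(A_k\eps_k^2)$. Their radial components are $O(A_j(r_j/r_k)^p\|g_j\|)$ and $O(A_n(r_n/r_k)^pB)$, respectively.
\end{itemize}
Summing, and using Lemmas \ref{sizes} and \ref{inner}, we get the stated bounds.

For $k=n-1$, the last formula in Proposition \ref{inter}(i) shows that $g_n$ contributes to $x\cdot w_{n-1}$ the term
$$A_nc_{n-1}\Big(\Re\big(i\kappa_m\mathcal M(g_n)r^{-m-\gamma}e^{im\vartheta}\big)+O(\eps_{n-1}^2\|g_n\|)\Big).$$
Since $\mathcal M(g_n)=\mathcal M(\phi)a_n+O([Qg_n])$ and $\nabla\Theta=bx$, we obtain \eqref{transfer}.
\end{proof}

\subsection{Closing the induction}

\begin{proof}[Proof of Proposition \ref{cascade}]
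We first improve all the bootstrap bounds except $|a_n|\le\delta$. In the first and last steps, primes denote derivatives in $\tau$.

\medskip\noindent$\bullet$ \emph{The ring $n$.} By Proposition \ref{energy} and Lemmas \ref{inner} and \ref{eqring},
$$|a_n'/a_n-\lambda|\lesssim|a_n|+\zeta^{1/2}(1+\tau)^me^{-\sigma\tau}+n^{-2}.$$
The right-hand side is $O(\delta)$. So is its integral, because $\tau\lesssim n\log n$. This gives (ii) and improves the last bound in (B1). The ratio $\rho=[Qg_n]/|a_n|$ satisfies $\rho'\le-\frac\sigma2\rho+C\delta$ and $\rho(0)\le1$. Hence
\begin{equation}\label{cone}
[Qg_n]\le(e^{-\sigma\tau/2}+C\delta)|a_n|\le\tfrac32|a_n|.
\end{equation}

\noindent$\bullet$ \emph{The outer rings.} For $k<n$ we have $\frac d{dt}\|g_k\|\le\sigma A_k\|g_k\|+C\mathcal F_k$. Put
$$S_k=A_nW_{k,n}E_n+\sum_{j=k}^{n-1}A_jW_{k,j}f_j.$$
Since $A_k\le(1-\zeta)A_n$, the definition of $Y_k$ gives
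$$\tfrac d{dt}Y_k-\sigma A_kY_k\ge\tfrac14\sigma\zeta S_k.$$
On the other hand, $(r_j/r_k)^pW_{j,i}=\Gamma^{k-j}W_{k,i}$ and $|a_n|\le2E_n/\Gamma$. Summing the geometric series in $j$, we find $\mathcal F_k\lesssim(\Gamma^{-1}+k^{-2})S_k$. As $\Gamma^{-1}=\zeta^2$, we conclude that
$$\tfrac d{dt}(\|g_k\|-Y_k)\le\sigma A_k(\|g_k\|-Y_k).$$
The strict inequality $\|g_k\|<Y_k$ therefore persists.

\medskip\noindent$\bullet$ \emph{The tails.} Let $k\le n$. By Lemma \ref{eqring}, the rescaled radial velocity on $\A$ is $O(A_kk^{-4})$ before the $k$-th stage, and $O(A_k|a_k|)$ during it. Its time integral is therefore $O(\delta)$.

Rescale by $r_k$ and apply Proposition \ref{barrier} on the two components of $\A'\setminus\A_0$. On the outer side we apply it to $\theta_k$, and on the inner side to $\theta_k-A_kr_k^\gamma\Theta(0)$. We do the same for $\bar\theta_k$, with zero velocity. This gives
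$$|\theta_k-\bar\theta_k|\lesssim e^{-cX}\quad\text{outside }r_k\A',\qquad X=r_k/\sqrt{\nu t}\ge N^3.$$
Interpolating with the $L^1$ bound and with \eqref{smooth}, we bound the first norm in (B3) by
$$C(X/r_N)^Ce^{-c'X}\le\varpi/4.$$
Lemma \ref{inner} gives the same bound for the second norm. The same argument shows that (B3) holds for small $t>0$, since $\int_0^t\|u\|_\infty\to0$ as $t\to0$.

Consequently the bootstrap continues until $|a_n|=\delta$. This occurs at a finite time $t_n$, because $|a_n|$ grows exponentially. Before $t_{n+1}$ we had $|a_n|\le Y_n<\delta$, so (i) holds. The duration $\tau_n=A_n(t_n-t_{n+1})$ satisfies
\begin{equation}\label{dur}
\tau_n=\sigma^{-1}\log(\delta/\bar a_n)+O(\delta).
\end{equation}
In particular $e^{-\sigma\zeta\tau_n/4}=o(1)$ and $E_n(t_n)\le3\Gamma\delta$.

\medskip\noindent$\bullet$ \emph{Passing to the next ring.} By \eqref{transfer} and \eqref{cone},
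$$a_{n-1}'=(1-\zeta)\lambda\,a_{n-1}+c_{n-1}a_n\big(\lambda\varkappa+O(\delta+e^{-\sigma\tau/2})\big)+O(n^{-2}Y_{n-1}).$$
We use Duhamel's formula on $[0,\tau_n]$. Recall that $Y_{n-1}=f_{n-1}+\Gamma c_{n-1}E_n$, and note that $e^{-(1-\zeta)\sigma\tau}Y_{n-1}$ is increasing. The last term therefore contributes
$$O(n^{-2}\tau_nY_{n-1}(t_n))=o(c_{n-1}).$$
The initial value contributes at most
$$e^{(1-\zeta)\sigma\tau_n}Y_{n-1}(t_{n+1})\le f_{n-1}(t_n)+4\Gamma^3c_{n-1}\delta\,e^{-\sigma\zeta\tau_n}=o(c_{n-1}).$$
By (ii), $a_n(\tau)=a_n(t_n)e^{-\lambda(\tau_n-\tau)}(1+O(\delta))$. The remaining term thus contributes
\begin{align*}
c_{n-1}a_n(t_n)\int_0^{\tau_n}e^{-\zeta\lambda(\tau_n-\tau)}&\big(\lambda\varkappa+O(\delta+e^{-\sigma\tau/2})\big)\,d\tau\\
&=c_{n-1}a_n(t_n)\Big(\frac{\varkappa+O(\delta)}\zeta+o(1)\Big).
\end{align*}
This proves (iii). It also gives $\zeta^{-1/2}c_{n-1}\le\bar a_{n-1}\le\zeta^{-2}c_{n-1}$ when $\zeta$ is small.

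Similarly,
$$[Qg_{n-1}]'\le\tfrac\sigma3[Qg_{n-1}]+C\big(c_{n-1}|a_n|+n^{-2}Y_{n-1}\big).$$
Here there is no resonance, and we get $[Qg_{n-1}](t_n)\lesssim\delta c_{n-1}$. Hence $[Qg_{n-1}](t_n)\le\bar a_{n-1}$.

At time $t_n$ we also have
$$f_{n-1}+\Gamma c_{n-1}E_n\le c_{n-1}^3+3\Gamma^2\delta c_{n-1}\le\Gamma^2\bar a_{n-1}\le E_{n-1}.$$
So, for $k<n-1$, the function $Y_k$ of the new stage starts above that of the old one. Finally, (B3) holds strictly for the new stage at $t_n$. This follows from the improved tail bounds and the Gaussian decay of $\bar\theta_n$. Thus \eqref{entry} holds with $n-1$ in place of $n$, and the induction is complete.
\end{proof}

\section{Proof of the main theorem}\label{s6}

We first adjust the radii to the given viscosities. We then show that the last active seed controls the phase of the solution at a fixed scale.

\subsection{Choice of the radii}

\begin{pro}\label{radii}
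The numbers $\eps_n$ can be chosen so that the set $\mathcal N=\{N:\nu^{(N)}\in\{\nu_j\}\}$ is infinite.
\end{pro}

\begin{proof}
Suppose that $\eps_n$ has been fixed for $n<n_1$. As the remaining ones vary, $\nu^{(N)}$ fills an interval $[x_N,4^{N-n_1}x_N]$, where $x_N\to0$ and $x_N/x_{N+1}\lesssim N^{16}$. For large $N$, consecutive intervals overlap. Their union therefore contains all small positive numbers, and in particular some $\nu_j$. Fix $\eps_n$ for $n<N$ accordingly, and iterate.
\end{proof}

\subsection{The phase at a fixed scale}
Fix $n>n_0$ and define
$$T_n=\frac{\log(1/c_n)}{2\sigma A_n}+\sum_{j>n}\frac{\log(1/c_j)}{\sigma A_j},\qquad\Phi_n(x)=\frac{(\chi\phi^*)(x/r_n)}{A_nr_n^{2+\gamma}}.$$
Note that $T_n\to0$ as $n\to\infty$. Put
$$Z_N(z)=\int\theta^{\nu^{(N)}}(T_n,x)\Phi_n(x)\,dx.$$
This is a continuous function of $z$ for the product topology.

\begin{pro}\label{wind}
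Let $N$ be large, and fix all coordinates of $z$ except $z_N$. On the circle $|z_N|=1$ we have $|Z_N|\ge c_n/2$, and the loop $z_N\mapsto Z_N$ has winding number one.
\end{pro}

\begin{proof}
By \eqref{entry} and \eqref{dur}, $\tau_j=\sigma^{-1}\log(1/c_j)+O(\log(1/\zeta))$ for $j<N$. Also $\tau_N/A_N\to0$ as $N\to\infty$. The errors add up to $O(\zeta^{-1}\log(1/\zeta))/A_n$, which is $o(\log(1/c_n))/A_n$. Hence $t_{n+1}<T_n<t_n$, and $|a_n(T_n)|\ge c_n$. Radial functions are orthogonal to $\Phi_n$. By (B3), the difference $Z_N-a_n(T_n)$ is therefore negligible.

Each $a_j$ is jointly continuous in $t$ and $z_N$. The time $t_j$ is a first hitting time, and the crossing is transversal by Proposition \ref{cascade}(ii). Thus $t_j$ is continuous in $z_N$.

The loop $a_N(0)=s_Nz_N$ has winding number one. Since $a_j$ does not vanish on $[t_{j+1},t_j]$, the loops $a_j(t_{j+1})$ and $a_j(t_j)$ are homotopic in $\mathbb C\setminus\{0\}$. By Proposition \ref{cascade}(iii), the quotient $a_{j-1}(t_j)/a_j(t_j)$ stays in a fixed open half-plane. So the winding number is the same at every step, and it equals one for $a_n(T_n)$.
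\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\bar\theta_0$ be the datum \eqref{data} with $z=0$, and write \eqref{data} as $\bar\theta_0+\xi_z$. The $n$-th term of $\bar\theta_0$ has $C^\alpha$ norm $O(A_nr_n^{\gamma-\alpha})$ and $H^s$ norm $O(A_nr_n^{1+\gamma-s})$. The $n$-th term of $\xi_z$ has $C^{m-3}$ norm $O(A_nr_n^\gamma)$. For $\alpha<\gamma$ and $s<1+\gamma$ these three series converge, because $r_n$ decays faster than any geometric sequence.

Hence $z\mapsto\xi_z$ is a homeomorphism from the product of closed unit discs onto a compact set $\mathcal X\subset C_c^K$. On the support of the $n$-th seed we have $\bar\theta_0\ge A_{n-1}r_{n-1}^\gamma\Theta(0)$, which dominates that seed. So all the data are nonnegative.

Fix $n>n_0$, an integer $N_1$, and an open arc $I$ with rational endpoints. Consider the set of $z$ such that
$$|Z_N(z)|>c_n/3\quad\text{and}\quad\arg Z_N(z)\in I\qquad\text{for some }N\in\mathcal N,\ N\ge N_1.$$
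This set is open. It is also dense: by Proposition \ref{wind}, we can enter it by changing only the coordinate $z_N$, with $N\in\mathcal N$ arbitrarily large. Let $\mathcal G$ be the image in $\mathcal X$ of the intersection of these countably many sets. By Baire's theorem, $\mathcal G$ is a dense $G_\delta$.

Let $\xi\in\mathcal G$, $t_*>0$ and $\varphi\in\R$. Choose $n$ with $T_n<t_*$. Along a subsequence of $\mathcal N$, the bounded sequence $Z_N$ converges to a point of $e^{i\varphi}[c_n/3,\infty)$.

The solutions $\theta^\nu$ are bounded in $L^\infty_t(L^1\cap L^\infty)$, and $\partial_t\theta^\nu$ is bounded in $L^\infty_tH^{-2}$. After a further extraction, they converge weakly in $L^2$, locally uniformly in time. To pass to the limit we argue as in \cite{R}. If $k$ is the odd kernel of $u[\cdot]$ and $\psi$ is a test function, then
$$\int\theta\,u[\theta]\cdot\nabla\psi=\frac12\iint\theta(x)\theta(y)\,(\nabla\psi(x)-\nabla\psi(y))\cdot k(x-y)\,dx\,dy.$$
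The kernel on the right defines a compact operator on $L^2$. The limit is therefore a weak solution with datum $\theta_0$.

This proves the precise statement with $t=T_n$, $\Phi=\Phi_n$ and $\eta=c_n/3$. Different values of $e^{i\varphi}$ give limits that differ at time $T_n$. By weak continuity they also differ as distributions on $(0,t_*)\times\R^2$.
\end{proof}

\appendix
\section{The kernels}\label{ap}

We gather here the properties of $G_n$ used in Sections \ref{s2} and \ref{s3}.

\begin{lem}\label{ker}
Let $d_\gamma=2c_\gamma\sin(\pi\gamma/2)$ and $C_\gamma=\gamma c_\gamma\int_\R(1+z^2)^{-1-\gamma/2}dz$.
\begin{enumerate}
\item[(i)] For $n\ge1$ and $s\neq0$,
$$G_n(s)=d_\gamma\int_{|s|}^\infty\frac{e^{-n\tau}\,d\tau}{(2\cosh\tau-2\cosh s)^{\gamma/2}},$$
and in this integral $2\cosh\tau-2\cosh s\ge\tau^2-s^2$.
\item[(ii)] $e^{(1+\gamma/2)|s|}G_1(s)$ has a finite limit as $|s|\to\infty$.
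\item[(iii)] As $h\to0$, we have $h^{\gamma-1}\big(e^{-(1+\gamma/2)hy}G_1(hy)-G_1(h)\big)\to E(y)$ in $L^1(-3,3)$.
\end{enumerate}
\end{lem}

\begin{proof}
Replace $\cos n\eta$ by $e^{in\eta}$ in the definition of $G_n$ and push the contour upwards. The vertical sides cancel by periodicity. The two sides of the cut $\{i\tau:\tau>|s|\}$ carry the phases $e^{\pm i\pi\gamma/2}$, and this gives the formula in (i). The inequality follows from the Taylor series of $\cosh$. Item (ii) follows from (i) after shifting $\tau$ by $|s|$.

For (iii), differentiate the definition of $G_1$ and substitute $\eta=|s|z$. This gives
$$G_1'(s)=-(C_\gamma+o(1))\operatorname{sgn}(s)|s|^{-\gamma}\qquad\text{as }s\to0.$$
By dominated convergence, $h^{\gamma-1}(G_1(hy)-G_1(h))\to E(y)$ in $L^1(-3,3)$. Moreover $G_1(s)\lesssim1+|\log|s||$ near $0$. The exponential factor therefore changes this expression by $O(h^\gamma|\log h|)$ in $L^1$.
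\end{proof}

\begin{thebibliography}{99}
\bibitem{ACM} D. Albritton, M. Colombo, G. Mescolini. Vanishing viscosity non-unique solutions to the forced 2D Euler equations. arXiv:2507.19257.
\bibitem{BTW} C. Bardos, E. S. Titi, E. Wiedemann. Vanishing viscosity as a selection principle for the Euler equations: the case of 3D shear flow. arXiv:1208.2352.
\bibitem{BM} A. Bressan, R. Murray. On self-similar solutions to the incompressible Euler equations. \emph{J. Differential Equations} 269 (2020), 5142--5203.
\bibitem{BS} A. Bressan, W. Shen. A posteriori error estimates for self-similar solutions to the Euler equations. \emph{Discrete Contin. Dyn. Syst.} 41 (2021), 113--130.
\bibitem{BCCDS} E. Bru\`e, M. Colombo, G. Crippa, C. De Lellis, M. Sorella. Onsager critical solutions of the forced Navier--Stokes equations. arXiv:2212.08413.
\bibitem{BJN} E. Bru\`e, R. Jin, Q.-H. Nguyen. Flexibility for the SQG equation with an $L^{4/3+}$ active scalar. arXiv:2608.16641.
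\bibitem{BSV} T. Buckmaster, S. Shkoller, V. Vicol. Nonuniqueness of weak solutions to the SQG equation. \emph{Comm. Pure Appl. Math.} 72 (2019), 1809--1874.
\bibitem{CFMS} \'A. Castro, D. Faraco, F. Mengual, M. Solera. Unstable vortices, sharp non-uniqueness with forcing, and global smooth solutions for the SQG equation. arXiv:2502.10274.
\bibitem{Ch} H. Choi. Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity. arXiv:2610.37653.
\bibitem{Co} M. P. Coiculescu. Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II. arXiv:2610.30655, arXiv:2611.10211.
\bibitem{CMT} P. Constantin, A. J. Majda, E. Tabak. Formation of strong fronts in the 2-D quasigeostrophic thermal active scalar. \emph{Nonlinearity} 7 (1994), 1495--1533.
\bibitem{CFMR} D. C\'ordoba, M. A. Fontelos, A. M. Mancho, J. L. Rodrigo. Evidence of singularities for a family of contour dynamics equations. \emph{Proc. Natl. Acad. Sci. USA} 102 (2005), 5949--5952.
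\bibitem{DLP} L. De Rosa, M. Latocca, J. Park. Global existence, Hamiltonian conservation and vanishing viscosity for the surface quasi-geostrophic equation. arXiv:2509.01268.
\bibitem{DY} L. De Rosa, U. K. Yuzbasioglu. Hamiltonian compactness and dissipation for the generalized SQG equation in the inviscid limit. arXiv:2604.19732.
\bibitem{GG} C. Garc\'ia, J. G\'omez-Serrano. Self-similar spirals for the generalized surface quasi-geostrophic equations. arXiv:2207.12363.
\bibitem{Hex} The Hexagon manuscript (2026), as cited in \cite{Ch,H1,H2}.
\bibitem{H1} T. Y. Hou, X. Qin, P. Song, W. Zhang. Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity. arXiv:2610.40553.
\bibitem{H2} T. Y. Hou, X. Qin, P. Song, W. Zhang. A sharp uniqueness-nonuniqueness dichotomy for neutral vortex arrays in 2D Euler equations. arXiv:2610.40552.
\bibitem{Lin} Z. Lin. Instability of some ideal plane flows. \emph{SIAM J. Math. Anal.} 35 (2003), 318--356.
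\bibitem{M} F. Marchand. Existence and regularity of weak solutions to the quasi-geostrophic equations in the spaces $L^p$ or $\dot H^{-1/2}$. \emph{Comm. Math. Phys.} 277 (2008), 45--67.
\bibitem{MS} F. Mengual, M. Solera. Sharp nonuniqueness for the forced 2D Navier--Stokes and dissipative SQG equations. arXiv:2601.00331.
\bibitem{R} S. G. Resnick. \emph{Dynamical problems in non-linear advective partial differential equations}. PhD thesis, University of Chicago, 1995.
\bibitem{V} M. Vishik. Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II. arXiv:1805.09426, arXiv:1805.09440.
\bibitem{Wu} J. Wu. Inviscid limits and regularity estimates for the solutions of the 2-D dissipative quasi-geostrophic equations. \emph{Indiana Univ. Math. J.} 46 (1997), 1113--1124.
\end{thebibliography}

\end{document}
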